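\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}{Question}
\newtheorem{Problem}{Problem}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dbF}{\mathbb F}
\newcommand{\dbZ}{\mathbb Z}
\newcommand{\calC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\bg}{\mathbf g}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ad}{ad}

\begin{document}

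\title[Finite and residually finite groups that satisfy a law]
{On the $p$-length problem and the Burnside problem for groups that satisfy a law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated residually finite torsion group satisfying a non-trivial law is finite. For this we show that the $p$-length of a finite $p$-solvable group is bounded in terms of any law of its Sylow $p$-subgroup, which answers a question of Wilson (Kourovka Notebook, Problem~9.68), and that the Fitting height of a finite solvable group is bounded in terms of any of its laws.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

By the solution of the restricted Burnside problem, a finitely generated residually finite group of finite exponent is finite. The proof has two halves. Hall and Higman \cite{HH} reduced the problem to $p$-groups, subject to facts about finite simple groups which are now known, and Zelmanov treated $p$-groups by Lie methods. Having finite exponent can be viewed as two conditions at once: the group is torsion, and it satisfies a law.

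\begin{Definition}
Let $F$ be the free group on $x_1,\dots,x_k$ and let $1\neq w\in F$. A group $G$ \emph{satisfies the law $w$} if $w(\bg)=1$ for all $\bg\in G^k$. The length of the reduced word $w$ is denoted by $|w|$.
\end{Definition}

Neither condition alone forces a finitely generated residually finite group to be finite, as Golod's groups and $\dbZ$ show. Zelmanov \cite{Ze2} proved that together they do so for residually-$p$ groups. This leaves the following question, which goes back to his work on the restricted Burnside problem \cite{Ze1}.

\begin{Question}\label{q:burnside}
Is every finitely generated residually finite torsion group satisfying a law finite?
\end{Question}

What has been missing is the other half, a Hall--Higman reduction for an arbitrary law. The heart of the classical reduction is a bound for the $p$-length in terms of the exponent of a Sylow $p$-subgroup. Wilson \cite[Problem~9.68]{Ko} asked whether any law would do.

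\begin{Question}\label{q:wilson}
Let $p$ be a prime and $\mathfrak V$ a variety other than the variety of all groups. Are the $p$-lengths of the finite $p$-solvable groups with Sylow $p$-subgroups in $\mathfrak V$ bounded?
\end{Question}

As far as we know, both questions have remained open. We answer both affirmatively.

Our proof of Theorem~\ref{main:discrete} below uses a counting argument from the work of Barnea, Camina, Ershov and Lewis \cite{BCEL} on groups covered by conjugates of finitely many cyclic subgroups. They use the action on chief factors to descend to residually-$p$ groups, and then they count degrees in the dimension series. Their hypothesis allows only $O(\log N)$ degrees below $N$, so the series has a gap, and the group is linear by a theorem of Lazard. (An earlier instance of this route to linearity is \cite{LM}.) We use the same count twice in \S\ref{sec:discrete}. The descent needs a new argument, because a law gives no bound for the number of orbits on a chief factor. Here too the controlling quantity is a degree in the dimension series, namely that of the law itself.

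\subsection{Residually finite groups satisfying a law}

Counting degrees allows us to replace torsion by a weaker hypothesis.

\begin{Theorem}\label{main:discrete}
Let $G$ be a finitely generated residually finite group satisfying a law. Suppose that for all $x,y\in G$ there is $e\geq 1$ such that $\la x,y^e\ra$ is virtually polycyclic. Then $G$ is virtually polycyclic.
\end{Theorem}

Taking for $e$ the order of $y$, we obtain the answer to Question~\ref{q:burnside}.

\begin{Corollary}\label{cor:burnside}
Every residually finite torsion group satisfying a law is locally finite.
\end{Corollary}

\subsection{Finite groups satisfying a law}

Let $\Delta$ be the augmentation ideal of $\dbF_p[F]$. For $1\ne w\in F$ let $\deg_p(w)$ be the integer $d$ with $w-1\in\Delta^d\setminus\Delta^{d+1}$. One always has $\deg_p(w)\leq |w|$ (see \S\ref{sec:fox}). We write $l_p(G)$ for the $p$-length of $G$.

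\begin{Theorem}\label{main:plength}
Let $G$ be a finite $p$-solvable group whose Sylow $p$-subgroups satisfy the law $w$. Then
$$l_p(G)<14\cdot 3^{\deg_p(w)}\leq 14\cdot 3^{|w|}.$$
\end{Theorem}

For laws that bound the exponent or the derived length, much sharper estimates are classical: see \cite{HH} for odd $p$ and \cite{Br1,Br2} for $p=2$.

Khukhro and Shumyatsky \cite{KS} studied the \emph{non-$p$-solvable length} $\lambda_p(G)$. This is the least number of non-$p$-solvable factors in a normal series each of whose factors is either $p$-solvable or a direct product of non-abelian simple groups of order divisible by $p$. They proved that if $L_p$ is the largest $p$-length of a $p$-solvable subgroup of $G$, then
\begin{equation}\label{eq:KS}
\lambda_2(G)\leq 2L_2+1\qquad\text{and}\qquad \lambda_p(G)\leq L_p\ \text{ for odd }p.
\end{equation}
They also conjectured that any law of a Sylow $p$-subgroup bounds $\lambda_p(G)$. Fumagalli, Leinen and Puglisi \cite{FLP} confirmed this for $p=2$. Theorem~\ref{main:plength} and \eqref{eq:KS} give it for all primes.

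\begin{Corollary}\label{cor:KS}
If the Sylow $p$-subgroups of a finite group $G$ satisfy the law $w$, then $\lambda_p(G)<28\cdot 3^{\deg_p(w)}$.
\end{Corollary}

A general law does not limit the number of primes dividing $|G|$, so the $p$-lengths do not by themselves control the Fitting height $h(G)$. Our last theorem therefore needs a further argument.

\begin{Theorem}\label{main:fitting}
There is an absolute constant $c$ such that $h(G)\leq 2^{c|w|^4}$ for every finite solvable group $G$ satisfying the law $w$.
\end{Theorem}

\begin{Remark}
Theorems~\ref{main:plength} and~\ref{main:fitting} do not depend on the classification of finite simple groups. Theorem~\ref{main:discrete} and the two corollaries depend on it through \cite{Jo} and \cite{KS}.
\end{Remark}

We do not expect our bounds to be close to the truth.

\begin{Problem}
Can the bounds in Theorems~\ref{main:plength} and~\ref{main:fitting} be taken linear in $|w|$?
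\end{Problem}

\subsection{Outline of the paper}

\begin{itemize}
\item In \S\ref{sec:identities} we pass from laws of groups to identities of modules, and describe two situations in which an identity can be differentiated.
\item In \S\ref{sec:discrete} we deduce Theorem~\ref{main:discrete} from Theorems~\ref{main:plength} and~\ref{main:fitting}.
\item In \S\ref{sec:plength} we prove Theorem~\ref{main:plength}. Each differentiation lowers the degree of an identity by one and retains about a third of the $p$-length.
\item In \S\ref{sec:fitting} we prove Theorem~\ref{main:fitting}, using Theorem~\ref{main:plength} to discard small primes and to make actions coprime.
\end{itemize}

\section{Identities of modules in characteristic $p$}\label{sec:identities}

\subsection{Some facts about finite groups}

Groups act on the right, modules are finite-dimensional, and $\dbF$ is the algebraic closure of $\dbF_p$. If $G$ acts on a set, group or module $X$, then $G^X$ denotes the group induced on $X$, that is, $G$ modulo the kernel of the action.

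Both $l_p$ and $h$ are non-increasing under passage to subgroups and quotients and are subadditive in extensions. On a subdirect product each equals its maximum over the factors. We use these properties without comment. We also use freely that, for a prime $r$, a group of automorphisms of a finite $r$-group which acts trivially on the factors of a normal series is an $r$-group. The next lemma is standard; see \cite[\S1]{HH} and \cite[VI.5, VI.6]{Hu}.

\begin{Lemma}\label{lem:length}
Let $G$ be a finite $p$-solvable group.
\begin{itemize}
\item[(i)] If $G$ acts on a finite $p$-group $P\neq 1$, then $l_p(G^X)\geq l_p(G^P)-1$ for some $G$-composition factor $X$ of $P$.
\item[(ii)] If $p$ divides $|G|$, then $l_p(G^X)\geq l_p(G)-1$ for some $p$-chief factor $X$ of $G$.
\item[(iii)] $l_p(G)$ is at most the nilpotency class of a Sylow $p$-subgroup.
\item[(iv)] If $O_p(G)=1$, then $O_{p'}(G)$ contains its centralizer.
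\end{itemize}
\end{Lemma}

\begin{Lemma}\label{lem:critical}
Every finite $r$-group $R$ has a characteristic subgroup $C$ of exponent dividing $r^2$ such that $C/Z(C)$ is elementary abelian and the automorphisms of $R$ acting trivially on $C$ form an $r$-group.
\end{Lemma}

\begin{proof}
Thompson's critical subgroup $D$ has all these properties except possibly the bound on the exponent \cite[Theorem~5.3.11]{Go}. As $[D,D]$ is central in $D$ and has exponent dividing $r$, the map $x\mapsto x^{r^2}$ is an endomorphism of $D$. Take for $C$ its kernel. An $r'$-automorphism of $D$ fixing all elements of order dividing $r^2$ is trivial \cite[IV.5.12]{Hu}.
\end{proof}

\subsection{Degrees and derivatives}\label{sec:fox}

Write $w=x_{i_1}^{a_1}\cdots x_{i_m}^{a_m}$ with consecutive indices distinct, and let $p^{s_j}$ be the largest power of $p$ dividing $a_j\neq 0$. In the Magnus expansion $x_i\mapsto 1+X_i$ of $w$ over $\dbF_p$, the monomial $X_{i_1}^{p^{s_1}}\cdots X_{i_m}^{p^{s_m}}$ has nonzero coefficient. Hence $\deg_p(w)\leq |w|$.

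Let $\eps:\dbF_p[F]\to\dbF_p$ be the augmentation. The right Fox derivatives \cite{Fo} of $f\in\dbF_p[F]$ are determined by
$$f=\eps(f)+\sum_{i=1}^k (x_i-1)\,\partial_i f .$$
They satisfy $\partial_i(uv)=(\partial_iu)v+\partial_iv$ for $u,v\in F$. It is clear from the definition that
\begin{equation}\label{eq:degree}
f\in\Delta\setminus\Delta^{d+1}\quad\Longrightarrow\quad \partial_if\notin\Delta^d\ \text{ for some }i.
\end{equation}

Let $R$ be a normal subgroup of a finite $p$-group $K$, and let $a\mapsto\bar a$ be the map onto the $\dbF_p[K]$-module $R/\Phi(R)$. Given $\bg\in K^k$, $a\in R$ and an index $i$, let $\bg'$ be obtained from $\bg$ by replacing $g_i$ with $g_ia$. The product rule shows that for all $u\in F$,
\begin{equation}\label{eq:vary}
u(\bg')=u(\bg)\,a_u,\qquad\text{where } a_u\in R\ \text{ and }\ \bar a_u=\bar a\cdot(\partial_iu)(\bg).
\end{equation}

\begin{Definition}
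Let $G$ be a finite group and $M$ a $G$-module over $\dbF_p$ or $\dbF$. An element $f\in\dbF_p[F]$ is a \emph{$p$-identity} of $M$ if $M\cdot f(\bg)=0$ for all $\bg\in K^k$, where $K$ is a Sylow $p$-subgroup of $G$.
\end{Definition}

This notion does not depend on $K$. It is unchanged by extension of scalars and by replacing $G$ with $G^M$, and it is inherited by subgroups, submodules and quotient modules. Evaluating at the trivial tuple shows that every $p$-identity of a nonzero module lies in $\Delta$.

\begin{Lemma}\label{lem:blocks}
Suppose that $G$ permutes the summands of a decomposition $M=\bigoplus_{y\in Y}M_y$ into nonzero subspaces. Then every $p$-identity of $M$ is a $p$-identity of the permutation module $\dbF_p[Y]$.
\end{Lemma}

\begin{proof}
For one $y$ in each orbit of a Sylow $p$-subgroup $K$, choose a nonzero vector of $M_y$ fixed by the $p$-group $K_y$. The $K$-translates of these vectors form a basis of a copy of the permutation module of $K$ on $Y$.
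\end{proof}

\subsection{Differentiating an identity}

The following proposition is the main source of identities of smaller degree.

\begin{Proposition}\label{prop:perm}
Let $G$ act faithfully on a finite set $Y$ and let $f$ be a $p$-identity of $\dbF_p[Y]$. Then each $\partial_if$ is a $p$-identity of every chief factor of $G$ which is a $p$-group.
\end{Proposition}

\begin{proof}
Write $f=\sum_u c_uu$ and let $K$ be a Sylow $p$-subgroup of $G$.

We first show that $\partial_if$ is a $p$-identity of the $K$-module $A$ whenever $A$ is an elementary abelian normal subgroup of $K$. Fix $\bg\in K^k$ and $a\in A$, and use the notation of \eqref{eq:vary} with $R=A$. Let $O$ be an $A$-orbit and $A_O$ the kernel of $A$ on $O$. Choose $\theta:O\to A/A_O$ with $\theta(yb)=\theta(y)+b$ for $y\in O$ and $b\in A$. Extend $\theta$ by zero to $Y$, and then linearly to $\dbF_p[Y]$. For each $y\in Y$,
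$$0=\theta(yf(\bg'))-\theta(yf(\bg))=\sum_{u:\ yu(\bg)\in O}c_ua_u\pmod{A_O}.$$
Add these equations as $y$ runs over representatives of the $A$-orbits. Since $u(\bg)$ permutes the $A$-orbits, each $u$ is counted exactly once. Thus $a\cdot(\partial_if)(\bg)=\sum_uc_ua_u$ lies in $A_O$. This holds for every $O$, and $\bigcap_O A_O$ is trivial, as required.

Now let $X=N/N_0$ be a chief factor which is a $p$-group. Put $P_0=K\cap N$ and $H=N_G(P_0)\geq K$. Then $G=NH$ and $N$ centralizes $X$, so $X$ is isomorphic to an $H$-composition factor of $P_0$. Given $P_j$, let $Y_j$ be the set of $\Phi(P_j)$-orbits on $Y$ and let $P_{j+1}$ be the kernel of $P_j$ on $Y_j$. These subgroups are normal in $H$. If $P_{j+1}=P_j$, then $P_j=\Phi(P_j)(P_j)_y$ for all $y\in Y$, which forces $P_j=1$. So the series reaches $1$, and $X$ is isomorphic to an $H$-composition factor of some $P_j/P_{j+1}$. The latter is an elementary abelian normal subgroup of $K^{Y_j}$, and $\dbF_p[Y_j]$ is a quotient of $\dbF_p[Y]$. The previous paragraph, applied to $K^{Y_j}$, completes the proof.
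\end{proof}

\begin{Lemma}\label{lem:norm}
Let $R$ be a normal subgroup of a finite $p$-group $K$, let $\nu=\sum_{b\in R}b$, and let $M$ be an $\dbF[K]$-module with $M\nu\neq 0$. If $f$ is a $p$-identity of $M$, then each $\partial_if$ is a $p$-identity of $R/\Phi(R)$.
\end{Lemma}

\begin{proof}
The element $\nu$ is central in $\dbF[K]$. So $M\nu$ is a nonzero submodule, and it has a nonzero $K$-invariant linear functional. Extend this to a linear functional $\psi$ on $M$. Then $\tau(m)=\psi(m\nu)$ is nonzero and $K$-invariant. Define
$$\theta:M\to\dbF\otimes R/\Phi(R),\qquad \theta(m)=-\sum_{b\in R}\psi(mb)\otimes\bar b .$$
A change of variable gives $\theta(ma)=\theta(m)+\tau(m)\otimes\bar a$ for $a\in R$. Choose $m$ with $\tau(m)=1$. In the notation of \eqref{eq:vary},
\[
0=\theta(mf(\bg'))-\theta(mf(\bg))=1\otimes\bar a\cdot(\partial_if)(\bg).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{main:discrete}}\label{sec:discrete}

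In this section we take Theorems~\ref{main:plength} and~\ref{main:fitting} for granted. Fix a law $w$. Call a group \emph{admissible} if it is finitely generated, satisfies $w$, and for all its elements $x,y$ some $\la x,y^e\ra$ with $e\geq1$ is virtually polycyclic. Quotients and finitely generated subgroups of admissible groups are admissible. We begin with a version of Milnor's lemma \cite{Mi}.

\begin{Lemma}\label{lem:milnor}
If $G$ is admissible and $G/N$ is virtually polycyclic, then $N$ is finitely generated. In particular, a virtually solvable admissible group is virtually polycyclic.
\end{Lemma}

\begin{proof}
By induction along a subnormal series we may assume that $G/N=\la yN\ra$ is infinite cyclic. Then $N$ is generated by the $\la y\ra$-conjugates of finitely many elements $x$. If $\la x,y^e\ra$ is virtually polycyclic, the $\la y^e\ra$-conjugates of $x$ generate a finitely generated group, and $e$ conjugates of this group contain all $\la y\ra$-conjugates of $x$. The second assertion follows by induction on the derived length.
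\end{proof}

Let $D_n=D_n(G)$ be the dimension subgroups of a finitely generated group $G$ in characteristic $p$. The elements of $D_n\setminus D_{n+1}$ are said to have \emph{degree} $n$. The sum $\bigoplus_n D_n/D_{n+1}$ is a restricted Lie algebra, with operations induced by commutators and $p$th powers, and as such it is generated by $D_1/D_2$ \cite[Chapters~11,~12]{DDMS}. Let $\mathcal L$ be the Lie subalgebra generated by $D_1/D_2$. We need three known theorems.
\begin{itemize}
\item[(a)] (Wilson and Zelmanov \cite{WZ}) If $G$ satisfies a law, then $\mathcal L$ satisfies a polynomial identity.
\item[(b)] (Zelmanov \cite{Ze2}) A finitely generated Lie algebra with a polynomial identity, in which every commutator in the generators is ad-nilpotent, is nilpotent.
\item[(c)] (Lazard; see \cite[Chapters~7,~11]{DDMS}) If $D_n=D_{n+1}$ for some $n$, then the pro-$p$ completion of $G$ is $p$-adic analytic and embeds in some $\GL_m(\dbZ_p)$.
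\end{itemize}

Let $G$ be admissible and residually finite. As in \cite[\S5]{BCEL}, we proceed in three steps.

\smallskip
\emph{Step 1: $G$ is residually-$p$.} A virtually polycyclic subgroup $H$ of $G$ is a product of finitely many cyclic subgroups, say $s$ of them. Every element of $G/D_N$ has order less than $pN$, so $[H:H\cap D_N]\leq (pN)^s$. Hence the elements of $H$ have at most $s(1+\log_pN)$ different degrees below $N$.

Let $x$ have degree $1$ and $y$ degree $n$, and let $\bar x,\bar y$ be the corresponding homogeneous elements. Choose $e=p^je'$ with $p\nmid e'$ such that $H=\la x,y^e\ra$ is virtually polycyclic. The commutator $[x,y^e,\dots,y^e]\in H$ with $m$ entries $y^e$ lies in $D_{1+mnp^j}$. Its image in the component of that degree is a nonzero scalar times $\bar x(\ad\bar y)^{mp^j}$. By the count above, the degrees occurring in $H$ cannot fill an arithmetic progression. So some power of $\ad\bar y$ kills $\bar x$. For large $i$ the derivation $(\ad\bar y)^{p^i}$ therefore kills $D_1/D_2$, and hence $\mathcal L$.

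By (a) and (b), $\mathcal L$ is nilpotent, say of class $m$. The restricted algebra generated by $\mathcal L$ is spanned by the iterated $p$th powers of a homogeneous basis of $\mathcal L$. Thus every degree occurring in $G$ has the form $ip^j$ with $i\leq m$. Only $O(\log N)$ such numbers lie below $N$, so $D_n=D_{n+1}$ for some $n$. By (c), $G$ is linear. Since it satisfies a law, it is virtually solvable by the Tits alternative \cite{Ti}, and Lemma~\ref{lem:milnor} applies.

\smallskip
\emph{Step 2: $G$ is residually (finite nilpotent).} By Step~1, the largest residually-$p$ quotient $G_p$ of $G$ is virtually polycyclic for every $p$. Finitely generated torsion-free nilpotent groups are residually-$2$, so the Hirsch length of $G_2$ bounds the Hirsch lengths of all nilpotent quotients of $G$. Hence some factor $\gamma_m G/\gamma_{m+1}G$ is finite. If $p$ does not divide its order, then $\gamma_mG$ maps trivially to every finite $p$-quotient of $G$. So $G$ embeds in the product of $G/\gamma_mG$ and finitely many groups $G_p$, and it is virtually polycyclic.

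\smallskip
\emph{Step 3: the general case.} Let $\mathcal F_n$ be the class of finite groups with a normal series of length at most $n$ whose factors are nilpotent or are direct products of non-abelian simple groups. By Corollary~\ref{cor:KS} for $p=2$ and Theorem~\ref{main:fitting}, all finite groups satisfying $w$ lie in one $\mathcal F_n$. We show by induction on $n$ that an admissible residually-$\mathcal F_n$ group $G$ is virtually polycyclic. The case $n=0$ is trivial.

Let $G/N$ be the largest residually-$\mathcal F_{n-1}$ quotient of $G$. It is virtually polycyclic by induction, so $N$ is finitely generated by Lemma~\ref{lem:milnor}. In a quotient of $G$ belonging to $\mathcal F_n$, the image of $N$ lies in the lowest term of the series. By a theorem of Jones \cite{Jo}, only finitely many non-abelian finite simple groups satisfy $w$. Let $N_0$ be the intersection of the kernels of all homomorphisms from $N$ to these groups. Then $N_0$ has finite index in $N$ and is residually (finite nilpotent). By Step~2, $N_0$ is virtually polycyclic, and hence so are $N$ and $G$. \qed

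\section{Groups whose Sylow $p$-subgroups satisfy a law}\label{sec:plength}

We deduce Theorem~\ref{main:plength} from the following statement.

\begin{Proposition}\label{prop:step}
Let $t\geq 40$ and let $G$ be a finite $p$-solvable group with $l_p(G)\geq 3t+3$. Let $f$ be a $p$-identity of a faithful irreducible $\dbF_p[G]$-module $M$. Then some subgroup $H$ of $G$ has an irreducible $\dbF_p[H]$-module $X$ such that $l_p(H^X)\geq t$ and every $\partial_if$ is a $p$-identity of $X$.
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{main:plength}]
Put $t_0=40$ and $t_d=3t_{d-1}+3$, so that $t_d<42\cdot 3^d$. We claim that if an irreducible $\dbF_p$-module $M$ for a $p$-solvable group $H$ has a $p$-identity outside $\Delta^{d+1}$, then $l_p(H^M)<t_d$. For $d=0$ there is no such module. The induction step is Proposition~\ref{prop:step} combined with \eqref{eq:degree}.

Now let $G$ be as in the theorem, of order divisible by $p$, and let $d=\deg_p(w)$. Then $w-1$ is a $p$-identity of the regular module $\dbF_p[G]$. By \eqref{eq:degree} and Proposition~\ref{prop:perm}, every $p$-chief factor of $G$ has a $p$-identity outside $\Delta^d$. The claim and Lemma~\ref{lem:length}(ii) give $l_p(G)\leq t_{d-1}<14\cdot 3^d$.
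\end{proof}

As in \cite{HH}, the difficult case of Proposition~\ref{prop:step} comes from normal subgroups of symplectic type, and we treat those first. Tensor decompositions are a familiar tool here; see, for instance, \cite{Be}.

\subsection{Normal subgroups of symplectic type}\label{sec:symplectic}

In this subsection $M$ is a vector space over $\dbF$, $H$ is a finite subgroup of $\GL(M)$, and $f$ is a $p$-identity of $M$. We are given a prime $q\ne p$ and a normal $q$-subgroup $Q$ of $H$ such that $Z(Q)$ consists of scalars and $V=Q/Z(Q)$ is elementary abelian. Commutation defines a non-degenerate $H$-invariant alternating form on $V$.

If $U\leq V$ is non-degenerate, its preimage $Q_U$ spans a full matrix algebra of degree $|U|^{1/2}$. The algebras attached to pairwise orthogonal non-degenerate subspaces $U_j$, $j\in J$, commute. Therefore
\begin{equation}\label{eq:tensor}
M=W\otimes\bigotimes_{j\in J}M_j,\qquad \dim M_j=|U_j|^{1/2},
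\end{equation}
where $Q_{U_j}$ acts faithfully and irreducibly on $M_j$ and trivially on the other factors.

Let $K\leq H$ be a $p$-group permuting the $U_j$. By the Skolem--Noether theorem, each $g\in K$ is a tensor product of isomorphisms $W\to W$ and $M_j\to M_{jg}$, which are unique up to scalars. Thus $K$ acts projectively on $W$, and the stabilizer $K_j$ acts projectively on $M_j$. A finite $p$-subgroup of $\PGL_m(\dbF)$ lifts uniquely to a $p$-subgroup of $\SL_m(\dbF)$, since the centre of the latter is a finite $p'$-group. We may therefore regard these actions as linear and unipotent. In particular $K$ fixes a line $W_0\leq W$, and we can choose complete flags in the $M_j$ which are permuted by $K$.

\begin{Lemma}\label{lem:orthogonal}
Suppose that $L\leq H$ permutes the summands of an orthogonal direct decomposition of $V$ into nonzero subspaces $U_j$, $j\in J$. Then $f$ is a $p$-identity of the $L$-module $\dbF_p[J]$.
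\end{Lemma}

\begin{proof}
Let $K$ be a Sylow $p$-subgroup of $L$, and let $S_j<S_j'$ be the terms of dimensions $1$ and $2$ of flags as above. The subspaces
$$E_0=W_0\otimes\bigotimes_jS_j,\qquad E_1=\sum_j W_0\otimes S'_j\otimes\bigotimes_{i\neq j}S_i$$
are $K$-invariant, and $E_1/E_0$ is a direct sum of lines which $K$ permutes as it permutes $J$. Apply Lemma~\ref{lem:blocks} to $K$ and $E_1/E_0$.
\end{proof}

The next proof builds a regular submodule inside a tensor product, in the spirit of \cite{BK}.

\begin{Lemma}\label{lem:extraspecial}
Suppose that $L\leq H$ leaves invariant a non-degenerate subspace $U\leq V$. Let $P$ be a normal $p$-subgroup of $L^U$ such that
\begin{itemize}
\item[(i)] $Z(P)$ is cyclic of order at most $p^2$;
\item[(ii)] $P/Z(P)$ is elementary abelian of order $p^{2n}$ with $n\geq 21$;
\item[(iii)] $[P,P]$ fixes no nonzero vector of $U$.
\end{itemize}
Then each $\partial_if$ is a $p$-identity of the $L$-module $P/Z(P)$.
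\end{Lemma}

\begin{proof}
Let $K$ be a Sylow $p$-subgroup of $L$, so that $P\leq K^U$. Applying \eqref{eq:tensor} to the single subspace $U$ and using the line $W_0$, we obtain a $KQ_U$-submodule $M_0$ on which $Q_U$ is faithful and irreducible. An element of $K$ centralizing $U$ centralizes $Q_U$, so it is a scalar on $M_0$ and hence trivial there. Thus $K^U$ acts faithfully on $M_0$, normalizing $Q_U$. By Lemma~\ref{lem:norm}, it suffices to find $m\in M_0$ and $\varphi\in M_0^*$ with
\begin{equation}\label{eq:delta}
\varphi(m)=1,\qquad \varphi(mg)=0\quad\text{for all }1\neq g\in P.
\end{equation}

\emph{Step 1: a tensor decomposition.} The group $[P,P]=\la z\ra$ has order $p$, and commutation makes $P/Z(P)$ a symplectic space. The preimage of a maximal isotropic subspace is abelian of rank at least $n$. So $P$ has an elementary abelian subgroup $A$ of rank $n-2$ containing $z$. It is normal, and $A\cap Z(P)=\la z\ra$. Let $A_j$, $j\in J$, be the complements to $\la z\ra$ in $A$, and let $C=C_P(A)$. Then $P/C$ acts regularly on $J$, and
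$$|J|=p^{n-3},\qquad |C|\leq p^{n+5},\qquad [C:A_j]\leq p^8,\qquad Z(C)=A_j\times Z(P).$$

By (iii) and coprime action, $U$ is the orthogonal direct sum of the subspaces $U_j=C_U(A_j)$. An absolutely irreducible representation of $P$ in characteristic $q$ which is non-trivial on $z$ has degree $p^n$. So $\dim U\geq p^n$ and $\dim U_j\geq p^3\geq 8$. We obtain $M_0=\bigotimes_j M_j$ with $\dim M_j\geq 16$, and lines $S_j\leq M_j$ permuted by $P$.

\emph{Step 2: the kernel of $C$ on $M_j/S_j$ is $A_j$.} This kernel $N$ contains $A_j$, since $A_j$ centralizes $U_j$. Suppose that $z\in N$, so that $z-1$ has rank at most $1$ on $M_j$. Take a non-central $v\in Q_{U_j}$. Then $[z,v]=z^{-1}z^v$ fixes a subspace of $M_j$ of codimension at most $2$. By (iii), $[z,v]$ is a non-central element of $Q_{U_j}$. It is therefore conjugate to its product with a scalar other than $1$, and its fixed space has dimension at most $\frac12\dim M_j$. This contradicts $\dim M_j\geq16$. Hence $z\notin N$. It follows that $[N,C]=1$, so $N\leq A_j\times Z(P)$ and $N=A_j$.

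\emph{Step 3: a covering of $C\setminus\{1\}$.} We find a subset $T\subseteq J$ of size prime to $p$ and elements $c_j\in C\setminus A_j$, $j\in T$, such that the cosets $c_jA_j$ cover $C\setminus\{1\}$.

Choose them one at a time. A non-trivial element of $C$ lies in at most $|J|/2$ of the $A_j$. So, as long as at most $|J|/4$ indices have been used, there is an unused $j$ such that at least a quarter of the uncovered non-trivial elements lie outside $A_j$. One non-trivial coset of $A_j$ then contains a proportion at least $1/(4p^8)$ of the uncovered non-trivial elements. The process ends after at most
$$\lceil 4p^8(n+5)\ln p\rceil\leq 4p^9(n+5)-1$$
steps. It does not run out of indices, because $4p^9(n+5)\leq |J|/4$ for $n\geq21$. If the number of indices used is divisible by $p$, add one more, with $c_j=z$.

\emph{Step 4: proof of \eqref{eq:delta}.} For $j\in T$, Step~2 shows that $c_j$ is a non-trivial unipotent operator on $M_j/S_j$, and so is not a scalar. Choose $m_j\in M_j$ and $\varphi_j\in M_j^*$ with
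$$\varphi_j(S_j)=0,\qquad \varphi_j(m_j)=1,\qquad \varphi_j(m_jc_j)=0.$$
For $j\notin T$ choose $m_j\in S_j$ and $\varphi_j$ with $\varphi_j(m_j)=1$. Put $m=\bigotimes m_j$ and $\varphi=\bigotimes\varphi_j$, so that $\varphi(m)=1$.

If $1\neq g\in C$, then $g\in c_jA_j$ for some $j\in T$, and the $j$th factor of $\varphi(mg)$ vanishes. If $g\in P\setminus C$, then all orbits of $g$ on $J$ have size $p$, so $Tg\neq T$. Hence $jg\in T$ for some $j\notin T$. The factor of $mg$ in position $jg$ lies in $S_{jg}$, and again $\varphi(mg)=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}

Suppose that the conclusion fails, and put $l=l_p(G)$. A module for a section of $G$ is also a module for a subgroup, so the conclusion fails for all sections $H$ of $G$ too. Proposition~\ref{prop:perm} and Lemma~\ref{lem:length}(ii) then yield:
\begin{itemize}
\item[($*$)] if a section $H$ of $G$ acts on a finite set $Y$ and $f$ is a $p$-identity of $\dbF_p[Y]$, then $l_p(H^Y)\leq t$.
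\end{itemize}

\emph{Step 1: there are a prime $q\neq p$ and a $q$-subgroup $Q_0$ with $l_p(N_G(Q_0)^{Q_0})=l$.} We have $O_p(G)=1$, since $M$ is faithful and irreducible. Let $N=O_{p'}(G)$. For each prime $q$ dividing $|N|$ choose a Sylow $q$-subgroup $N_q$ of $N$, and put $E_q=NC_G(N_q)$. By the Frattini argument, $E_q$ is normal in $G$ and $G/E_q$ is a quotient of $N_G(N_q)/C_G(N_q)$.

Let $S$ be a Sylow $p$-subgroup of $E=\bigcap_qE_q$. As $E=NC_E(N_q)$, the group $S$ centralizes a conjugate of $N_q$ for every $q$. So $S$ centralizes $N$, and $S=1$ by Lemma~\ref{lem:length}(iv). Thus $l=l_p(G/E)=l_p(G/E_q)$ for some $q$, and we take $Q_0=N_q$.

\smallskip
\emph{Step 2: passage to symplectic type.} Put $H_0=N_G(Q_0)$ and let $Q_1\leq Q_0$ be given by Lemma~\ref{lem:critical}. Then $l_p(H_0^{Q_1})=l$. Let $Y$ be the set of homogeneous components of $M\otimes\dbF$ as a $Q_1$-module, and let $H_1\geq Q_1$ be the kernel of $H_0$ on $Y$. By Lemma~\ref{lem:blocks} and ($*$), $l_p(H_1^{Q_1})\geq l-t$.

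The group $Q_1$ is a subdirect product of its images on the components. So for some component, the images $H$ of $H_1$ and $Q$ of $Q_1$ satisfy $l_p(H^Q)\geq l-t$. On this component $Z(Q)$ acts by scalars, and we are in the setting of \S\ref{sec:symplectic}. The kernel of $H^Q\to H^V$ is a $q$-group, so $l_p(H^V)\geq l-t$.

\smallskip
\emph{Step 3: the next $p$-layer.} Let $N_1/N_0$ be a $p$-chief factor of $H^V$ as in Lemma~\ref{lem:length}(ii). Let $P_0$ be a Sylow $p$-subgroup of $N_1$, and let $L_0$ be its normalizer in $H^V$. By the Frattini argument $l_p(L_0^{P_0})\geq l-t-1$. If $P_1\leq P_0$ is given by Lemma~\ref{lem:critical}, then $l_p(L_0^{P_1})\geq l-t-2$.

Decompose $V$ into homogeneous $\dbF_q[P_1]$-components, and merge each component with the one of dual type. This gives an orthogonal decomposition of $V$ whose summands are permuted by $L_0$. Let $L\geq P_1$ be the kernel of this permutation action. By Lemma~\ref{lem:orthogonal} and ($*$), $l_p(L^{P_1})\geq l-2t-2$. As in Step~2, there is a summand $U$ such that $P=P_1^U$ satisfies $l_p(L^P)\geq l-2t-2$. By Lemma~\ref{lem:length}(i), some $L$-composition factor $X$ of $P$ has
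$$l_p(L^X)\geq l-2t-3\geq t.$$

Every irreducible $P$-submodule of $U$ is faithful. Hence $Z(P)$ is cyclic, of order at most $p^2$, and no non-trivial normal subgroup of $P$ fixes a nonzero vector of $U$. On a composition factor of $Z(P)$ the group $L$ induces a $p'$-group, so $X$ is isomorphic to a composition factor of $P/Z(P)$. This quotient is elementary abelian and symplectic, of order $p^{2n}$ say. The Sylow $p$-subgroups of $\GL_{2n}(\dbF_p)$ have class $2n-1$, so Lemma~\ref{lem:length}(iii) gives $2n-1\geq t\geq40$, and $n\geq 21$.

Lemma~\ref{lem:extraspecial}, applied to the preimage of $L$ in $H$, now shows that every $\partial_if$ is a $p$-identity of $X$. This contradicts our assumption. \qed

\section{Solvable groups satisfying a law}\label{sec:fitting}

Fix a law $w$ of length $\ell\geq2$ (the case $\ell=1$ is trivial) and put $\kappa=14\cdot3^\ell$. Let $G$ be a finite solvable group satisfying $w$, with Hall $p'$-subgroup $G_{p'}$. By Theorem~\ref{main:plength}, the upper $p$-series of $G$ has at most $\kappa-1$ factors which are $p$-groups. It has at most $\kappa$ other factors, and these are sections of $G_{p'}$. Thus
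\begin{equation}\label{eq:hall}
h(G)+1\leq\kappa\,(h(G_{p'})+1).
\end{equation}

Let $\calC$ be the class of finite solvable groups which satisfy $w$ and whose orders have no prime divisor $\leq\ell^3$. These groups have odd order.

\begin{Definition}
An \emph{abelian chain of length $n$} for $G$ is a sequence $M_0,\dots,M_n$ of nonzero $G$-modules over finite prime fields with the following property. For each $i<n$, the characteristics of $M_i$ and $M_{i+1}$ differ, and $M_{i+1}$ is a normal subgroup of $G^{M_i}$ on which $G$ acts by conjugation.
\end{Definition}

\begin{Proposition}\label{prop:abelian}
Let $t\geq1$ and let $G\in\calC$ have $h(G)\geq10\kappa^3t$. Then for some prime $r$, the group $G$ has an elementary abelian $r$-subgroup $B$ and an $r'$-subgroup $L$ normalizing $B$ with $h(L^B)\geq t$.
\end{Proposition}

\begin{Proposition}\label{prop:chain}
No group in $\calC$ has an abelian chain of length $2\ell$.
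\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{main:fitting}]
We claim that if $H\in\calC$ acts coprimely on an elementary abelian group $M$ and $h(H^M)\geq(10\kappa^3)^n$, then some subgroup of $H$ has an abelian chain of length $n$ starting with $M$. This is clear for $n=0$. For $n>0$, Proposition~\ref{prop:abelian} gives $B,L\leq H^M$ with $h(L^B)\geq(10\kappa^3)^{n-1}$. By induction some $L_1\leq L$ has an abelian chain $B=M_1,\dots,M_n$. Let $BL_1$ act on these modules through $BL_1/B\cong L_1$. Then $M,M_1,\dots,M_n$ is an abelian chain for the preimage of $BL_1$ in $H$.

The claim and the two propositions show that every group in $\calC$ has Fitting height less than $(10\kappa^3)^{2\ell+1}$. For an arbitrary finite solvable $G$ satisfying $w$, apply \eqref{eq:hall} once for each prime $p\leq\ell^3$. This gives $h(G)\leq\kappa^{\ell^3}(10\kappa^3)^{2\ell+1}$, which is at most $2^{c\ell^4}$ for an absolute constant $c$.
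\end{proof}

\subsection{Finding abelian subgroups}

\begin{Lemma}\label{lem:coprime}
Let $\bar K$ be a quotient of $K\in\calC$ with $h(\bar K)\geq2\kappa t$, where $t\geq1$. Then for some prime $r$ there are an $r$-subgroup $R\leq K$ and an $r'$-subgroup $L\leq N_K(R)$ such that $h(L^{\bar R})\geq t$, where $\bar R$ is the image of $R$ in $\bar K$.
\end{Lemma}

\begin{proof}
The Fitting subgroup of $\bar K$ contains its centralizer. So for some $r$, the subgroup $\bar R=O_r(\bar K)$ satisfies $h(K^{\bar R})\geq 2\kappa t-1$. Let $R$ be a Sylow $r$-subgroup of its preimage. Then $N_K(R)$ maps onto $\bar K$. Take for $L$ a Hall $r'$-subgroup of $N_K(R)$ and apply \eqref{eq:hall} to $K^{\bar R}$.
\end{proof}

\begin{Lemma}\label{lem:double}
Let $N\rtimes L$ have odd order, with $|N|$ and $|L|$ coprime, and let $A$ be a normal subgroup of $L$. Let $\chi$ be an irreducible complex character of $NL$ whose kernel contains neither $[N,N]$ nor $A$. Then $\chi|_L$ has an irreducible constituent of multiplicity at least $2$ whose kernel does not contain $A$.
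\end{Lemma}

\begin{proof}
Let $\varphi$ be an irreducible constituent of $\chi|_N$; it is non-linear. Let $I$ be its stabilizer in $L$ and $\hat\varphi$ its canonical extension to $NI$. By the theorems of Clifford and Gallagher \cite[Chapter~6]{Is}, $\chi|_L=\Ind_I^L(\hat\varphi|_I\cdot\beta)$ for an irreducible character $\beta$ of $I$.

By Glauberman's theorem \cite[Theorem~13.6]{Is}, for each $g\in I$ the value $\hat\varphi(g)$ is, up to sign, the degree of an irreducible character of $C_N(g)$. So it is an odd integer, and $\theta=(\hat\varphi|_I-1)/2$ is integer-valued. Both $2\theta$ and $|I|\theta$ are generalized characters, hence so is $\theta$. As $1+2\theta$ is a character of degree greater than $1$, $\theta$ is a nonzero character. We have
$$\chi|_L=\Ind_I^L\beta+2\Ind_I^L(\theta\beta).$$

It remains to see that $A\not\leq\Ker\Ind_I^L(\theta\beta)$. Otherwise $A\leq I$ and $\theta(a)\beta(a)=\theta(1)\beta(1)$ for all $a\in A$. Then $\theta(a)/\theta(1)$ is a rational root of unity of odd order, so it equals $1$, and $A\leq\Ker\beta$. Since $A$ is normal in $L$, this gives $A\leq\Ker\chi$, a contradiction.
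\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:abelian}]
A coprime group of automorphisms of an abelian $r$-group acts faithfully on the subgroup of elements of order dividing $r$ \cite[Theorem~5.2.4]{Go}. It is therefore enough to find $B$ abelian.

By Lemmas~\ref{lem:coprime} and~\ref{lem:critical}, there are an $r$-subgroup $C$, with $C/Z(C)$ elementary abelian, and an $r'$-subgroup $H$ normalizing it with $h(H^C)\geq5\kappa^2t$. If $h(H^{Z(C)})\geq t$, take $B=Z(C)$. Otherwise $H_1=C_H(Z(C))$ satisfies $h(H_1^C)\geq4\kappa^2t$. By coprimality, $C/Z(C)$ has an irreducible $H_1$-submodule $U$ with $h(H_1^U)\geq4\kappa^2t$. We shall find $L\leq H_1^U$ and an $L$-submodule $U_0\leq U$ on which the commutator map vanishes, with $h(L^{U_0})\geq t$. The preimages of $U_0$ in $C$ and of $L$ in $H_1$ are then as required.

Let $E$ be the finite field $\End_{H_1}(U)$. Over $E$ the module $U$ is absolutely irreducible, and its Brauer character $\chi$ is a faithful irreducible complex character of $H_1^U$. Lemma~\ref{lem:coprime} gives subgroups $R_1,K$ of $H_1^U$ of coprime orders with $h(K^{R_1})\geq2\kappa t$. Applied to $K$ and its quotient $K^{R_1}$, it gives subgroups $R_2,L$ of $K$ of coprime orders with $h(L^{\bar R_2})\geq t$. Put $N=R_1R_2$; this group is normalized by $L$ and has order prime to $|L|$.

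Let $A$ be the smallest normal subgroup of $L$ with $h(L/A)<t$. It acts non-trivially on $\bar R_2$, so $[[R_2,A],R_1]\neq1$. Some irreducible constituent of $\chi|_{NL}$ does not have this subgroup in its kernel, and Lemma~\ref{lem:double} applies to that constituent. Schur indices over finite fields are trivial. Hence $U$ contains an irreducible $E[L]$-module $U_1$ with multiplicity at least $2$ and with $h(L^{U_1})\geq t$.

If the commutator map vanishes on $U$, take $U_0=U_1$. Otherwise, composing it with a linear functional on $[C,C]$, we obtain a nonzero $H_1$-invariant alternating $\dbF_r$-form $b$ on $U$. It is non-degenerate, and every $H_1$-invariant bilinear $\dbF_r$-form on $U$ is $(u,v)\mapsto b(ue,v)$ for some $e\in E$. So the commutator map vanishes on every $E$-subspace on which $b$ vanishes. Taking adjoints with respect to $b$ is an automorphism of $E$ of order at most $2$. If it were trivial, $b$ would be the trace of an invariant $E$-bilinear form, and $\chi$ would be real. This is impossible for a non-trivial irreducible character of a group of odd order.

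If $b$ vanishes on $U_1$, take $U_0=U_1$. If not, $b$ is non-degenerate on $U_1$, and taking adjoints is a non-trivial involution of the finite field $D=\End_{E[L]}(U_1)\supseteq E$. The formula
$$b(\iota(u),\iota'(v))=b(u\cdot\eta(\iota,\iota'),v)\qquad(u,v\in U_1)$$
defines a hermitian form $\eta$ on the $D$-space $\Hom_{E[L]}(U_1,U)$. This space has dimension at least $2$ and $D$ is finite, so $\eta(\iota,\iota)=0$ for some $\iota\neq0$. Take $U_0=\iota(U_1)$.
\end{proof}

\subsection{Long abelian chains violate the law}

We make the path traced by $w$ injective one letter at a time. This device was used by Ab\'ert \cite{Ab} for separating permutation groups.

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Let $M_0,\dots,M_{2\ell}$ be an abelian chain for $G\in\calC$, and let $w_j$ be the initial segment of $w$ of length $j$. Say that a $G$-module $M$ has property $(F_j)$ if for every $G$-invariant spanning subset $Y$ of $M^*$ there are $y\in Y$ and $\bg\in G^k$ such that $yw_0(\bg),\dots,yw_j(\bg)$ are distinct. The module $M_{2\ell}$ has $(F_0)$, while $M_0$ cannot have $(F_\ell)$ because $w$ is a law. To reach a contradiction we show, for $j<\ell$, that $(F_j)$ for $M_{i+2}$ implies $(F_{j+1})$ for $M_i$.

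Put $A=M_{i+1}$ and $B=M_{i+2}$. Their characteristics $q$ and $r$ exceed $\ell^3$. Let $Y$ be an invariant spanning subset of $M_i^*$. Then $A$ acts faithfully on $Y$, so the invariant set
$$\Sigma=\{\sigma\in A^*:\ \sigma\text{ vanishes on the stabilizer }A_y\text{ of some }y\in Y\}$$
spans $A^*$. The weights of $B$ on $A^*\otimes\overline{\dbF}_q$ form an invariant spanning subset $\Omega$ of the character group of $B$, which we identify with $B^*$. Choose $\omega\in\Omega$ and $\bg$ as in $(F_j)$. From now on words act through their values at $\bg$. Choose $\sigma_0\in\Sigma$ with nonzero component of weight $\omega$.

For $\mathbf a\in A^k$ put $\mathbf a\bg=(a_1g_1,\dots,a_kg_k)$, a tuple in $G^{M_i}$. Then $u(\mathbf a\bg)=\delta_u(\mathbf a)\,u(\bg)$ for a linear map $\delta_u:A^k\to A$. For $\sigma\in A^*$ let $\Lambda(\sigma,u)=\sigma\circ\delta_u\in(A^*)^k$. We have
\begin{equation}\label{eq:cocycle}
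\Lambda(\sigma,uv)=\Lambda(\sigma,u)+\Lambda(\sigma u,v).
\end{equation}
The $s$th coordinates of $\Lambda(\sigma,x_s)$ and $\Lambda(\sigma,x_s^{-1})$ are $\sigma$ and $-\sigma x_s^{-1}$, and their other coordinates are zero. It follows that the map $(\tau_s)\mapsto\sum_s\tau_s(g_s-1)$ sends $\Lambda(\sigma,u)$ to $\sigma u-\sigma$. In particular $\Lambda(\sigma,u)\neq0$ whenever $\sigma u\neq\sigma$.

\smallskip
\emph{Step 1: there is $\sigma\in\Sigma$ with $\Lambda(\sigma,w_dw_c^{-1})\neq0$ for all $0\leq c<d\leq j+1$.} Take $\sigma=\sigma_0v$ with $v\in B$ uniformly random. Consider a non-empty sum $\sum_e\pm\sigma w_e$ of at most $\ell$ terms for which the weights $\omega w_e$ are distinct, and fix one index $e_0$. As a function of $v$, its component of weight $\omega w_{e_0}$ is a combination, with vector coefficients, of the characters $\omega w_{e_0}w_e^{-1}$. The character $\omega$ arises only from $e=e_0$, and its coefficient is nonzero. We draw two conclusions.
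\begin{itemize}
\item[(a)] The sum is nonzero with probability at least $1/\ell$. Indeed, the translates of this nonzero function span a space of dimension at most $\ell$, so $\ell$ translates of its support cover $B$. (This is the usual uncertainty principle.)
\item[(b)] If there are two terms, the sum vanishes with probability at most $1/r$, since vanishing prescribes the value at $v$ of a non-trivial character.
\end{itemize}

By (b), outside an event of probability at most $\binom{\ell+1}{2}/r<1/\ell$, we have $\sigma w_c\neq\sigma w_d$ for all pairs with $\omega w_c\neq\omega w_d$. This settles all such pairs.

At most one pair has $\omega w_c=\omega w_d$, and then $d=j+1$. For this pair, the letters of $w$ in positions $c+1,\dots,d$ trace a closed path from $\omega w_c$ in the Schreier graph of $\Omega$. The path is reduced and repeats no vertex apart from its endpoint, so it repeats no edge. By \eqref{eq:cocycle}, the $s$th coordinate of $\Lambda(\sigma,w_d)-\Lambda(\sigma,w_c)$ has one term $\pm\sigma w_e$ for each $x_s$-edge of the path, and $\omega w_e$ is the initial vertex of that edge. These weights are distinct. By (a), $\Lambda(\sigma,w_d)\neq\Lambda(\sigma,w_c)$ with probability at least $1/\ell$. This inequality settles the remaining pair: either $\sigma w_c\neq\sigma w_d$, or else \eqref{eq:cocycle} gives
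$$\Lambda(\sigma,w_dw_c^{-1})=\Lambda(\sigma,w_d)-\Lambda(\sigma,w_c)\neq 0.$$
So some $v$ works for all pairs.

\smallskip
\emph{Step 2: changing the tuple.} Choose $y\in Y$ with $\sigma(A_y)=0$, and let $\mathbf a\in A^k$ be uniformly random. Suppose that $yw_c(\mathbf a\bg)=yw_d(\mathbf a\bg)$, and put $u=w_dw_c^{-1}$. Then $y\delta_u(\mathbf a)=yu(\bg)^{-1}$. This determines $\delta_u(\mathbf a)$ modulo $A_y$, and hence the value at $\mathbf a$ of the nonzero linear functional $\Lambda(\sigma,u)$. So this event has probability at most $1/q$. Since $\binom{\ell+1}{2}<q$, there is $\mathbf a$ for which $yw_0(\mathbf a\bg),\dots,yw_{j+1}(\mathbf a\bg)$ are distinct. Lifting $\mathbf a\bg$ to $G$, we obtain $(F_{j+1})$ for $M_i$.
\end{proof}

\end{document}
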